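\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{teoRM}{Theorem}
\renewcommand{\theteoRM}{\Alph{teoRM}}
\theoremstyle{definition}
\newtheorem{ddef}[teo]{Definition}
\newtheorem{example}[teo]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title[A real separatrix theorem in all dimensions]{A real separatrix theorem in all dimensions and the instability of equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a germ of real analytic vector field at $(\R^n,0)$, with an isolated singularity of Poincar\'e--Hopf index different from $1$, has a trajectory that tends to the origin in positive time with a well-defined tangent. No non-degeneracy is assumed. If the vector field is polynomial, the trajectory can be taken in a Hardy field, and there is also a formal solution in the field of transseries. It follows that, in every odd dimension, an isolated singularity of an analytic vector field is the limit of a non-constant trajectory, in the past or in the future. This was proved by Brunella in dimension three. It also follows that a Lyapunov stable isolated singularity has index $(-1)^n$, and that isolated equilibria of volume-preserving analytic systems in odd dimension are unstable, which settles a conjecture studied by Kozlov and Treschev. Finally, a polynomial vector field on $\R^n$ whose positive trajectories are all bounded has a zero.
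\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

This article deals with germs of real analytic vector fields at $(\R^n,0)$, for arbitrary $n$. Our purpose is to decide, by means of a numerical invariant, that such a germ has a \emph{characteristic trajectory}, that is, a non-constant trajectory reaching the singular point with a tangent direction. These trajectories play the role of separatrices when no invariant curve is given by power series. The invariant is the \emph{Poincar\'e--Hopf index}, which for a holomorphic vector field is the Milnor number. The terms in italics are explained in Section \ref{sec-concepts}.

In the plane the question is well understood. A holomorphic foliation at $(\C^2,0)$ has an analytic separatrix, by the theorem of Camacho and Sad \cite{CS}, and J. Cano showed how to find it with the Newton polygon \cite{JC}. Fern\'andez-P\'erez, Garc\'ia Barroso and Mol \cite{FGM} recently described all the separatrices of a Newton non-degenerate foliation, a condition that they detect by comparing the Milnor and Newton numbers. In the real plane, Bendixson's formula \cite{Be} shows that an analytic singularity of index different from $1$ has characteristic trajectories. Dumortier \cite{Du} extended the planar theory to smooth vector fields satisfying a \emph{\L ojasiewicz inequality}, and Brunella and Miari \cite{BrM} related it to the Newton polygon.

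Much less is known in higher dimension. G\'omez-Mont and Luengo \cite{GL} found holomorphic vector fields at $(\C^3,0)$ without separatrices. On the positive side, Brunella \cite{Br} proved that an isolated singularity of an analytic vector field at $(\R^3,0)$ is the limit of a non-constant trajectory, in the past or in the future. His proof combines index arguments with desingularization results for vector fields in dimension three. Also in dimension three, Mol and Sanz S\'anchez \cite{MS} obtained a real formal separatrix in the presence of a first integral. In any dimension, Le Gal and Sanz S\'anchez \cite{LS} showed that a formal invariant curve, when one exists and is not contained in the singular locus, is asymptotic to a trajectory. The general existence results that we know of in arbitrary dimension need a suitable quasi-homogeneous truncation; see the book of Kozlov and Furta \cite{KF}.

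The same difficulty appears in stability theory. It has been conjectured that an isolated equilibrium of an analytic system with an invariant measure, in a space of odd dimension, is always unstable. Kozlov and Treschev \cite{KT} proved this when there is a quasi-homogeneous truncation with an isolated singularity, and gave a counterexample of class $C^\infty$. Likewise, an asymptotically stable equilibrium has index $(-1)^n$ \cite{KZ}, while Bonatti and Villadelprat \cite{BV} showed that, for $n\geq3$, a Lyapunov stable equilibrium of a $C^\infty$ vector field can have any index. To our knowledge, both questions were open for analytic vector fields in arbitrary dimension.

Our main result is Theorem \ref{teo-analytic}, in Section \ref{sec-analytic}: \emph{an analytic vector field at $(\R^n,0)$, with an isolated singularity of index different from $1$, has a characteristic trajectory in positive time}. The same holds for smooth vector fields satisfying a \L ojasiewicz inequality. We deduce it from the polynomial case, Theorem \ref{teo-polynomial} in Section \ref{sec-polynomial}, where the conclusion is stronger: the trajectory lies in a \emph{Hardy field}, so it does not oscillate with respect to any algebraic hypersurface, and the system has a formal solution in \emph{transseries}. Power series do not suffice, even for Newton non-degenerate vector fields in the plane (Example \ref{ex-log}). We do not claim non-oscillation for non-polynomial vector fields.

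The consequences are drawn in Section \ref{sec-stability}. Theorem \ref{teo-odd} extends Brunella's theorem to all odd dimensions, with a tangent direction. Theorem \ref{teo-stable} answers the two questions on stability. Theorem \ref{teo-bounded} states that a polynomial vector field whose positive trajectories are bounded has a zero, and that its total index is $(-1)^n$ when its zero set is compact. Cima and Llibre \cite{CL} proved this formula for generic bounded polynomial vector fields, and Jones and Yorke \cite{JY} showed that smooth bounded flows in $\R^3$ may have no zero.

The proof has three steps, and none of them desingularizes the vector field. First, given finitely many polynomials $f$, we consider the tangent vectors along which the derivative of each $\log|f|$ equals $\log|f|$ up to a bounded error. These \emph{logarithmic directions}, studied in Section \ref{sec-directions}, replace the edges of the Newton polygon. A degree argument shows that the vector field points in one of them on every small sphere. Next, a passage to the limit over all finite sets of polynomials produces an ordered differential field, obeying the rules of a Hardy field, in which the system has an infinitesimal solution. The transfer theorems of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH}, which are the main external input, turn this abstract solution into a trajectory. Finally, we show that such a trajectory survives perturbations of a high order fixed in advance. The use of the index in this problem goes back to \cite{Be,Br,KT}, and the description of non-oscillating trajectories by valuations to \cite{Ro,CMR}.

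\section{Some concepts on vector fields and differential fields}
\label{sec-concepts}

\subsection{Index and characteristic trajectories}

Let $V$ be a $C^\infty$ vector field near $0\in\R^n$, with an isolated zero at the origin. We write $Vf=\dd f(V)$ for a function $f$. The \emph{index} $\ind_0(V)$ is the degree of $V/|V|$ on a small sphere centered at $0$. It satisfies
\begin{equation}
\label{eq-sign}
\ind_0(-V)=(-1)^n\ind_0(V).
\end{equation}
We say that $V$ satisfies a \emph{\L ojasiewicz inequality} if there are $c>0$ and an integer $L\geq1$ such that
\begin{equation}
\label{eq-loj}
|V(x)|\geq c\,|x|^L \qquad\text{near } 0.
\end{equation}
Every real analytic vector field with an isolated zero has this property \cite[\S6]{BM}.

\begin{ddef}
A \emph{positive characteristic trajectory} of $V$ is a solution $x:[t_0,\infty)\to\R^n\setminus\{0\}$ of $x'=V(x)$ such that $x(t)\to0$ and $x(t)/|x(t)|$ has a limit as $t\to\infty$. A \emph{negative} one is a positive characteristic trajectory of $-V$.
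\end{ddef}

The origin is \emph{Lyapunov stable} if each of its neighborhoods contains the positive trajectories of all points of a smaller one, and \emph{unstable} otherwise. A negative characteristic trajectory forces instability.

\subsection{Hardy fields and $H$-fields}
\label{subsec-H}

A \emph{Hardy field} is a field of germs at $+\infty$ of differentiable real functions of $t$, closed under differentiation. Each of its elements has eventually constant sign, is eventually monotone and has a limit in $[-\infty,+\infty]$.

Let $K$ be an ordered field with a convex valuation ring $\OO$. We write $f\preceq g$ if $f\in\OO g$, and $f\prec g$ if $g\neq0$ and $f/g$ lies in the maximal ideal of $\OO$. A Hardy field is ordered by the eventual sign, and we take for $\OO$ the ring of bounded germs. Then $\preceq$ and $\prec$ mean $f=O(g)$ and $f=o(g)$.

\begin{ddef}[{\cite[\S\S10.1, 10.5]{ADH}}]
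\label{def-preH}
A \emph{pre-$H$-field} is an ordered field $K$ with a convex valuation ring $\OO$ and a derivation $f\mapsto f'$ such that, for all $f,g\in K$:
\begin{enumerate}[label=(H\arabic*)]
\item if $f>\OO$, then $f'>0$;
\item if $f\preceq1$ and $0\neq g\prec1$, then $f'\prec g'/g$.
\end{enumerate}
\end{ddef}

Extensions of pre-$H$-fields are required to preserve the ordering, the derivation and the relation $\preceq$. Hardy fields are pre-$H$-fields. One example is $\R(t)$, with $t>\R$ and $t'=1$. Another pre-$H$-field containing $\R(t)$ is the field $\T$ of \emph{transseries}, which consists of formal series built from $t$ and real constants by algebraic operations, exponentials and logarithms \cite[Appendix A]{ADH}.

The $\omega$-free newtonian Liouville closed $H$-fields of \cite{ADH} are called \emph{$H$-closed fields}. They are pre-$H$-fields, they are real closed, and each of their elements has an antiderivative. Beyond this, we only need the following results about them.

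\begin{teo}[Aschenbrenner, van den Dries and van der Hoeven]
\label{teo-ADH}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Every pre-$H$-field has an $H$-closed extension.
\item Two $H$-closed extensions of $\R(t)$ satisfy the same first order sentences, with parameters in $\R(t)$, in the language of ordered valued differential fields.
\item The field $\T$ is $H$-closed, and there is an $H$-closed Hardy field containing $\R(t)$.
\item If $K$ is $H$-closed, every monic linear differential operator of positive order over $K[\ii]$ is a product of operators of order one over $K[\ii]$.
\end{enumerate}
\end{teo}

Item (a) is in \cite[\S\S10.5, 11.7, 14.5]{ADH}. Item (b) is the quantifier elimination theorem \cite[Th.~16.0.1]{ADH}, together with the fact that a grounded pre-$H$-field, such as $\R(t)$, has a unique $\Lambda\Omega$-cut \cite[\S16.3]{ADH}. For (c), see \cite[Ch.~15]{ADH} and van der Hoeven's realization of the differentially algebraic transseries as a Hardy field \cite{vdH}. In fact every maximal Hardy field is $H$-closed \cite{ADH2}. Item (d) is in \cite[\S\S14.5, 5.8]{ADH}.

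From now on $\HH$ denotes a fixed Hardy field as in (c).

\section{Logarithmic directions}
\label{sec-directions}

Set $q(x)=|x|^2$. A finite set $S$ of non-zero polynomials in $\R[x_1,\dots,x_n]$ is called \emph{admissible} if it contains $x_1,\dots,x_n$ and $q$. Let $\ell:\R\to\R$ be the continuous function
\[
\ell(s)=s\log|s|,\qquad \ell(0)=0.
\]

\begin{ddef}
Let $S$ be admissible and $M>0$. The set of \emph{logarithmic directions} at $x\in\R^n$ is
\[
C_{S,M}(x)=\bigl\{w\in\R^n\ ;\ |\dd f_x(w)-\ell(f(x))|\leq M|f(x)|\ \text{ for all } f\in S\bigr\}.
\]
\end{ddef}

This set is convex. Its defining inequalities are closed in $(x,w)$, and those for $f=x_j$ bound $w$. Hence the graph
\begin{equation}
\label{eq-graph}
\{(x,w)\ ;\ |x|\leq1,\ w\in C_{S,M}(x)\}
\end{equation}
is compact.

\begin{example}
Let $n=2$ and let $(x,y)$ tend to the origin along a curve $y=ax^\kappa+\cdots$, with $a\neq0$ and $x>0$. The inequalities for the two coordinates give
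\[
w=\log x\,\bigl((1+o(1))\,x,\ (\kappa+o(1))\,y\bigr).
\]
So the condition that $A\,\dd x+B\,\dd y$ annihilates $w$ is, to leading order, $xA+\kappa yB=0$. This is the equation given by the initial polynomial of co-slope $\kappa$ in the Newton polygon method \cite{JC,FGM}. Adding polynomials to $S$ takes the place of the later steps of that method.
\end{example}

\begin{prop}
\label{prop-nonempty}
For every admissible $S$ there is $M>0$ such that $C_{S,M}(x)\neq\emptyset$ whenever $|x|\leq1$.
\end{prop}

\begin{proof}
We apply Hironaka's theorem, in the form given in \cite[Cor.~4.9]{BM}, to the product of the elements of $S$. It gives a real analytic manifold $Y$ and a proper surjective analytic map $\sigma:Y\to\R^n$ such that the pull-back of this product is locally a monomial times a unit. The same is then true of each factor. The preimage of the closed unit ball is compact, so it is covered by finitely many compact sets $Y_1,\dots,Y_p$, each contained in a chart with coordinates $y=(y_j)$ in which
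\[
f\circ\sigma=u_f\prod_j y_j^{a_{f,j}}\qquad(f\in S),
\]
where $u_f$ is analytic and has no zeros.

In such a chart consider the continuous vector field $E=\sum_j\ell(y_j)\,\partial/\partial y_j$. Where no coordinate vanishes,
\[
\frac{E(f\circ\sigma)}{f\circ\sigma}
=\sum_j a_{f,j}\log|y_j|+\frac{Eu_f}{u_f}
=\log|f\circ\sigma|-\log|u_f|+\frac{Eu_f}{u_f}.
\]
By continuity, the identity
\[
E(f\circ\sigma)-\ell(f\circ\sigma)=(f\circ\sigma)\Bigl(\frac{Eu_f}{u_f}-\log|u_f|\Bigr)
\]
holds on the whole chart. Let $M$ bound the absolute value of the last factor, for all $f\in S$ and on all the sets $Y_1,\dots,Y_p$. If $|x|\leq1$, choose a point $y\in\sigma^{-1}(x)$ and one of these sets containing it. Then $w=\dd\sigma_y(E(y))$ satisfies $\dd f_x(w)=E(f\circ\sigma)(y)$, so $w\in C_{S,M}(x)$.
\end{proof}

We fix such a constant $M=M_S$ for each $S$ and write $C_S(x)=C_{S,M_S}(x)$. It is not necessary to choose a logarithmic direction continuously in $x$. Convexity is enough for the next result, as in the degree theory of convex-valued maps \cite{CeL}.

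\begin{prop}
\label{prop-degree}
Let $V$ have an isolated zero at the origin, with $\ind_0(V)\neq1$, and let $S$ be admissible. For every small $\varepsilon>0$ there are a point $x$ with $|x|=\varepsilon$ and a number $c>0$ such that
\begin{equation}
\label{eq-basic}
|Vf(x)-c\,\ell(f(x))|\leq c\,M_S\,|f(x)|\qquad\text{for all } f\in S.
\end{equation}
\end{prop}

\begin{proof}
Take $\varepsilon<1$ so small that $\log\varepsilon^2<-M_S$ and $V$ has no zero with $0<|x|\leq\varepsilon$. Let $\Sigma$ be the sphere of radius $\varepsilon$. The inequality for $f=q$ gives
\begin{equation}
\label{eq-inward}
2\langle x,w\rangle\leq\varepsilon^2(\log\varepsilon^2+M_S)<0\qquad\text{for } x\in\Sigma,\ w\in C_S(x).
\end{equation}
In particular $0\notin C_S(x)$. Condition \eqref{eq-basic} says that $V(x)/c\in C_S(x)$. Suppose, by contradiction, that it never holds on $\Sigma$. Then, for each $x\in\Sigma$, the closed ray $[0,\infty)\,V(x)$ is disjoint from the non-empty compact convex set $C_S(x)$. Separating the two sets, we find $a\in\R^n$ with $\langle a,V(x)\rangle\geq0$ and $\langle a,w\rangle<0$ on $C_S(x)$. After adding to $a$ a small positive multiple of $V(x)$, we have
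\begin{equation}
\label{eq-separation}
\langle a,V(x)\rangle>0,\qquad \langle a,w\rangle<0\quad\text{for all } w\in C_S(x).
\end{equation}
Since the graph \eqref{eq-graph} is compact, the same vector $a$ satisfies \eqref{eq-separation} at all points of $\Sigma$ near $x$. The conditions are convex in $a$, so a partition of unity gives a continuous map $a:\Sigma\to\R^n$ satisfying \eqref{eq-separation} at every point.

The segment from $V(x)$ to $a(x)$ avoids the origin, by the first inequality. The segment from $a(x)$ to $x$ also avoids it, because both endpoints have negative scalar product with any element of $C_S(x)$, by \eqref{eq-inward} and \eqref{eq-separation}. Thus $V|_\Sigma$ is homotopic to the inclusion of $\Sigma$ in $\R^n\setminus\{0\}$, and $\ind_0(V)=1$. This is a contradiction.
\end{proof}

\section{The separatrix theorem for polynomial vector fields}
\label{sec-polynomial}

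In this section $V$ is a polynomial vector field on $\R^n$ with an isolated real zero at the origin. We first solve the system $x'=V(x)$ in an abstract differential field.

\begin{prop}
\label{prop-preH}
If $\ind_0(V)\neq1$, there are a pre-$H$-field $K$, containing $\R$ as a field of constants, and a non-zero $\xi\in K^n$ such that
\[
\xi_1,\dots,\xi_n\prec1\qquad\text{and}\qquad \xi'=V(\xi).
\]
\end{prop}

\begin{proof}
The proof consists of two passages to the limit. The constants $M_S$ are not uniform in $S$, so the order of the two limits matters.

\smallskip
\noindent\emph{First limit: $\varepsilon\to0$, with $S$ fixed.}
Let $\R^*$ be the ultrapower of $\R$ with respect to a non-principal ultrafilter on the positive integers. It is an ordered field, and its elements bounded by some real number form a convex valuation ring $\OO^*$. The functions $\log$ and $\ell$ extend to $\R^*$ termwise. Apply Proposition \ref{prop-degree} to a sequence of radii tending to zero. The resulting sequences of points and of numbers define a non-zero $\xi_S\in(\R^*)^n$, with coordinates $\prec1$, and an element $c_S>0$ of $\R^*$, which satisfy \eqref{eq-basic}.

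In the following assertions all functions are evaluated at $\xi_S$. Let $f,g\in S$ with $g\neq0$ at $\xi_S$, and set $h=f/g$.
\begin{enumerate}[label=(\roman*)]
\item If $f=0$, then $Vf=0$.
\item If $h>\OO^*$, then $Vh>0$.
\item If $h\preceq1$, then $Vh\preceq c_S$.
\item If $0\neq h\prec1$, then $c_S\prec Vh/h$.
\end{enumerate}
Assertion (i) is immediate from \eqref{eq-basic}, and it gives (iii) when $h=0$. If $h\neq0$, divide the inequalities \eqref{eq-basic} for $f$ and $g$ by $|f|$ and $|g|$, and subtract. We get
\begin{equation}
\label{eq-logder}
\Bigl|\frac{Vh}{h}-c_S\log|h|\Bigr|\leq2M_S\,c_S .
\end{equation}
Here $M_S$ is a real number. If $h>\OO^*$, then $\log h$ is larger than every real number, which gives (ii). If $0\neq h\prec1$, then $\log|h|$ is smaller than every real number, which gives (iv). If $h\preceq1$, then $\ell(h)\preceq1$, and $|Vh|\leq c_S(|\ell(h)|+2M_S|h|)$ gives (iii).

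Combining (iii) and (iv), we eliminate $c_S$. If $h_1$ and $h_2$ are quotients of elements of $S$ whose denominators do not vanish at $\xi_S$, then
\begin{enumerate}[label=(\roman*),start=5]
\item $h_1\preceq1$ and $0\neq h_2\prec1$ imply $Vh_1\prec Vh_2/h_2$.
\end{enumerate}

\smallskip
\noindent\emph{Second limit: $S$ exhausts the polynomials.}
For each non-zero polynomial $f$, consider the collection of admissible sets containing $f$. These collections have the finite intersection property, so they belong to a common ultrafilter. Let $(\mathcal R,\OO_{\mathcal R})$ be the ultrapower of $(\R^*,\OO^*)$ with respect to it. This is an ordered field containing $\R$, with a convex valuation ring containing $\R$. The family $(\xi_S)$ defines a non-zero point $\xi\in\mathcal R^n$ with coordinates $\prec1$.

For fixed polynomials, (i), (ii) and (v) are first order statements about the point $\xi_S$ in the ordered valued field $(\R^*,\OO^*)$. They are true whenever $S$ contains the polynomials involved. By \L o\'s's theorem they hold at $\xi$, in $(\mathcal R,\OO_{\mathcal R})$, for all polynomials.

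Let $K=\R(\xi)\subset\mathcal R$, with the induced ordering and with $\OO=\OO_{\mathcal R}\cap K$. By (i), the prime ideal of polynomials vanishing at $\xi$ is stable under $V$. Therefore
\[
h(\xi)'=(Vh)(\xi)
\]
defines a derivation of $K$ which vanishes on $\R$, and $\xi'=V(\xi)$. Since $\OO$ is convex and contains $1$, an element of $K$ is larger than $\OO$ exactly when it is positive and lies outside $\OO_{\mathcal R}$. So (ii) is axiom (H1) of Definition \ref{def-preH}, and (v) is axiom (H2).
\end{proof}

\begin{teoRM}
\label{teo-polynomial}
Let $V$ be a polynomial vector field on $\R^n$ with an isolated zero at the origin, and suppose that $\ind_0(V)\neq1$. Then the system $x'=V(x)$ has a non-zero solution with coordinates $\prec1$ in $\T^n$, and also one in $\HH^n$. The latter is a positive characteristic trajectory of $V$ along which every polynomial has eventually constant sign.
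\end{teoRM}

\begin{proof}
Take $K$ and $\xi$ from Proposition \ref{prop-preH}, and an $H$-closed extension $F$ of $K$, by Theorem \ref{teo-ADH}(a). We check that $F$ is an extension of $\R(t)$.

Set $g=q(\xi)$, so that $0\neq g\prec1$. Since $V(0)=0$, the polynomial $Vq$ has order at least two at the origin. Hence $g'/g=(Vq)(\xi)/q(\xi)\preceq1$. Choose $t\in F$ with $t'=1$. If $t\preceq1$, then (H2) gives $1=t'\prec g'/g\preceq1$, which is absurd. So $t$ lies outside the valuation ring of $F$, and (H1), applied to $-t$, excludes $t<0$. Thus $t$ is larger than this valuation ring, which contains $\R$. It follows that $\R(t)\subset F$ carries the standard ordering, valuation and derivation.

The sentence
\[
\exists\,x_1,\dots,x_n\ \bigl(x\neq0,\quad x_1\prec1,\ \dots,\ x_n\prec1,\quad x'=V(x)\bigr)
\]
has real parameters and is true in $F$. By Theorem \ref{teo-ADH}(b) and (c), it is true in $\T$ and in $\HH$.

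A solution $\gamma\in\HH^n$ is the germ of a non-zero trajectory tending to the origin. As $\HH$ is real closed, it contains $|\gamma|$ and the coordinates of $\gamma/|\gamma|$, which therefore have limits. It also contains $f(\gamma)$ for every polynomial $f$, and this gives the last assertion.
\end{proof}

The radial vector field shows that the index $1$ must be excluded. The next example shows that transseries cannot be replaced by power series.

\begin{example}
\label{ex-log}
Identify $\R^2$ with $\C$ and consider $z'=-z^2+\ii z^3$, which has index $2$. Its components are
\[
P=y^2-x^2-3x^2y+y^3,\qquad Q=-2xy+x^3-3xy^2 .
\]
The Newton polygon of $Q\,\dd x-P\,\dd y$ has vertices $(0,3)$, $(2,1)$ and $(4,0)$. The Newton and Milnor numbers are both $4$, so the complexified foliation is Newton non-degenerate in the sense of \cite{FGM}.

The tangent cone is $y(x^2+y^2)=0$, so a real formal separatrix would have a Puiseux series $y=y(x)$ of order $\kappa>1$, with $P\,\dd y/\dd x=Q$. If $\kappa<2$, the terms of order $\kappa+1$ give $\kappa=2$, a contradiction. If $\kappa\geq2$ and $a$ is the coefficient of $x^2$, the terms of order $3$ give $-2a=-2a+1$. Hence there is no real formal separatrix.

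On the other hand, the time along a trajectory is $1/z-\ii\log z+\ii\log(1-\ii z)$, up to a constant. The trajectories that tend to the origin as $t\to\infty$ satisfy
\[
x\sim\frac1t,\qquad y\sim\frac{\log t}{t^2}.
\]
\end{example}

\section{Analytic vector fields}
\label{sec-analytic}

We now apply Theorem \ref{teo-polynomial} to a Taylor polynomial of an analytic vector field and correct the resulting trajectory. The trajectory depends on the degree of the polynomial, so this degree has to be chosen before the trajectory is known. The point of the next two lemmas is that the linearized equation can be solved with a loss depending only on $n$ and on the exponent in \eqref{eq-loj}. The first is a version over $\HH$ of Perron's triangularization \cite{Pe}.

\begin{lem}
\label{lem-triangular}
Let $A$ be an $n\times n$ matrix with bounded entries in $\HH$. There is a unitary matrix $U$, with entries in $\HH[\ii]$, such that
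\[
B=U^{-1}AU-U^{-1}U'
\]
is upper triangular. The entries of $B$ above the diagonal are bounded.
\end{lem}

\begin{proof}
Let $\mathcal M$ be a non-zero finite-dimensional differential module over $\HH[\ii]$, with operator $D$, and let $v\in\mathcal M$ be non-zero. Take a monic operator $\Lambda$ of least order with $\Lambda v=0$. By Theorem \ref{teo-ADH}(d) we can write $\Lambda=(D-b)\Lambda_1$, with $b\in\HH[\ii]$. Then $\Lambda_1v$ is non-zero and spans a $D$-stable line. Passing to the quotient and repeating, we see that $\mathcal M$ has a complete flag of $D$-stable subspaces.

Apply this to $\HH[\ii]^n$ with $D=\dd/\dd t-A$. Since $\HH$ is real closed, the Gram--Schmidt process gives an orthonormal basis adapted to the flag. If $U$ is the matrix with these columns, the stability of the flag says that $U'-AU=-UB$ with $B$ upper triangular. The matrix $U^{-1}U'$ is skew-Hermitian, so
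\[
B+B^*=U^{-1}(A+A^*)U.
\]
The right-hand side is bounded, and above the diagonal the entries of $B+B^*$ are those of $B$.
\end{proof}

Let $r\in\HH$ be positive and tend to $0$, and set $\lambda=-r'/r>0$. For a continuous function $g$ on $[t_0,\infty)$ and $k\in\R$, write
\[
\|g\|_k=\sup_{t\geq t_0}\frac{|g(t)|}{r(t)^k}.
\]

\begin{lem}
\label{lem-inverse}
Let $A$ be as in Lemma \ref{lem-triangular}, and suppose that $\lambda\geq r^L$ for large $t$, where $L\geq1$. For all $k\in\R$ outside a finite set, there is a constant $C_0$ with the following property. For every large $t_0$ there is a linear operator $\mathcal I$ which assigns to each continuous $g:[t_0,\infty)\to\R^n$ with $\|g\|_{k+nL}<\infty$ a solution $\zeta=\mathcal Ig$ of
\[
\zeta'=A\zeta+g\qquad\text{with}\qquad\|\zeta\|_k\leq C_0\,\|g\|_{k+nL}.
\]
\end{lem}

\begin{proof}
Consider first a scalar equation $y'=by+g$, with $b\in\HH[\ii]$. Let $\beta\in\HH$ be the real part of $b$. The quotient $\beta/\lambda$ has a limit in $[-\infty,+\infty]$. Let $\kappa$ be a real number such that $-\kappa$ is not this limit. Then there is $\theta>0$ such that one of the inequalities
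\[
\beta\geq-(\kappa-\theta)\lambda,\qquad\beta\leq-(\kappa+\theta)\lambda
\]
holds for all large $t$. Suppose that $|g|\leq\lambda r^\kappa$. In the first case, set
\[
y(t)=-\int_t^\infty\exp\Bigl(-\int_t^sb\Bigr)g(s)\,\dd s .
\]
The exponential has modulus at most $(r(t)/r(s))^{\kappa-\theta}$, so
\[
|y(t)|\leq r(t)^{\kappa-\theta}\int_t^\infty\lambda r^{\theta}\,\dd s=\frac{r(t)^\kappa}{\theta}.
\]
In the second case, set
\[
y(t)=\int_{t_0}^t\exp\Bigl(\int_s^tb\Bigr)g(s)\,\dd s .
\]
Now the exponential has modulus at most $(r(t)/r(s))^{\kappa+\theta}$, so
\[
|y(t)|\leq r(t)^{\kappa+\theta}\int_{t_0}^t\lambda r^{-\theta}\,\dd s\leq\frac{r(t)^\kappa}{\theta}.
\]
Since $r^{\kappa+L}\leq\lambda r^\kappa$, in both cases we obtain a solution, linear in $g$, with
\begin{equation}
\label{eq-scalar}
\|y\|_\kappa\leq\theta^{-1}\|g\|_{\kappa+L}.
\end{equation}

For the system, put $\zeta=U\eta$, with $U$ from Lemma \ref{lem-triangular}. The equation becomes
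\[
\eta_j'=B_{jj}\,\eta_j+\sum_{l>j}B_{jl}\,\eta_l+(U^{-1}g)_j\qquad(j=1,\dots,n).
\]
We solve it for $j=n,n-1,\dots,1$, using \eqref{eq-scalar} with $b=B_{jj}$ and $\kappa=k+(j-1)L$. This excludes at most $n$ values of $k$. Assume, by descending induction, that $\|\eta_l\|_{k+(l-1)L}$ is bounded by a constant times $\|g\|_{k+nL}$ for all $l>j$. As $r\leq1$, $U$ is unitary and the $B_{jl}$ with $l>j$ are bounded, the forcing term of the $j$-th equation satisfies a bound of the same kind in the norm $\|\cdot\|_{k+jL}$. Then \eqref{eq-scalar} gives the bound for $\eta_j$. None of the constants depends on $t_0$, once $t_0$ is large. Finally, $A$ and $g$ are real, so we may take for $\mathcal Ig$ the real part of $U\eta$.
\end{proof}

\begin{teoRM}
\label{teo-analytic}
Let $V$ be a germ of real analytic vector field at $(\R^n,0)$ with an isolated zero or, more generally, a germ of $C^\infty$ vector field with $V(0)=0$ satisfying a \L ojasiewicz inequality. If $\ind_0(V)\neq1$, then $V$ has a positive characteristic trajectory.

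More precisely, for every integer $m\geq2$ there are a trajectory $x(t)$ of $V$ and a non-zero $\gamma\in\HH^n$, tending to $0$, such that $|x(t)-\gamma(t)|\leq|\gamma(t)|^m$ for large $t$.
\end{teoRM}

\begin{proof}
Take $L$ as in \eqref{eq-loj}. We may assume that $m\geq nL+1$. Let $P$ be the Taylor polynomial of $V$ of degree $N=m+nL+1$. Near the origin,
\begin{equation}
\label{eq-taylor}
|V-P|=O(|x|^{N+1}),\qquad|DV-DP|=O(|x|^N).
\end{equation}
In particular $|V-P|\leq|V|/2$. So $P$ also satisfies a \L ojasiewicz inequality with exponent $L$, and $\ind_0(P)=\ind_0(V)\neq1$. By Theorem \ref{teo-polynomial} there is a non-zero $\gamma\in\HH^n$ with $\gamma\to0$ and $\gamma'=P(\gamma)$. Set $r=|\gamma|\in\HH$.

The quotients $\gamma_j'/r'$ lie in $\HH$, so they have limits in $[-\infty,+\infty]$. By l'H\^opital's rule these are the limits of $\gamma_j/r$, which are finite. Hence $|P(\gamma)|=|\gamma'|=O(|r'|)$, and the \L ojasiewicz inequality gives $-r'\geq c'r^L$ for some $c'>0$. Thus
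\[
\lambda=-r'/r\geq c'r^{L-1}\geq r^L\qquad\text{for large } t.
\]
The matrix $A=DP(\gamma)$ has bounded entries in $\HH$. Choose $k\in(m,m+1)$ outside the finite set of Lemma \ref{lem-inverse}, and let $C_0$ and $\mathcal I$ be given by that lemma.

The curve $x=\gamma+\zeta$ is a trajectory of $V$ if and only if
\[
\zeta'=A\zeta+G(\zeta),\qquad\text{where}\quad G(\zeta)=V(\gamma+\zeta)-P(\gamma)-A\zeta .
\]
By \eqref{eq-taylor} we have $|G(0)|\leq C_1r^{N+1}$. For $|\zeta|\leq r^k$, since $N>k>1$, we also have
\[
|DG(\zeta)|=|DV(\gamma+\zeta)-DP(\gamma)|\leq C_1r^k .
\]
Here $C_1$ does not depend on $t$. The function $r$ is eventually decreasing. So, for large $t_0$ and for continuous $\zeta,\tilde\zeta:[t_0,\infty)\to\R^n$ in the closed unit ball of $\|\cdot\|_k$,
\begin{align*}
\|\mathcal IG(0)\|_k&\leq C_0C_1\,r(t_0)^{N+1-k-nL},\\
\|\mathcal IG(\zeta)-\mathcal IG(\tilde\zeta)\|_k&\leq C_0C_1\,r(t_0)^{k-nL}\,\|\zeta-\tilde\zeta\|_k .
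\end{align*}
Both exponents of $r(t_0)$ are positive. For $t_0$ large enough, both constants on the right are less than $1/2$, and $\zeta\mapsto\mathcal IG(\zeta)$ is a contraction of this ball into itself. Its fixed point gives a trajectory $x=\gamma+\zeta$ of $V$ with $|x-\gamma|\leq r^k\leq r^m$. Since $m\geq2$, this trajectory is non-zero, tends to the origin and has the same limit direction as $\gamma$.
\end{proof}

Some condition such as \eqref{eq-loj} is needed for smooth vector fields. Indeed, the examples of \cite{BV} have arbitrary index and are stable in both directions of time.

The index of a holomorphic vector field, regarded as a real one, is its Milnor number. Theorems \ref{teo-polynomial} and \ref{teo-analytic} therefore have the following consequence, which applies in particular to the examples without separatrices of \cite{GL}.

\begin{cor}
Let $X$ be a germ of holomorphic vector field at $(\C^d,0)$ with an isolated zero of Milnor number at least $2$. For every $\vartheta\in\R$, the real flow of $e^{\ii\vartheta}X$ has a positive characteristic trajectory. If $X$ is polynomial, then $z'=X(z)$ has a non-zero infinitesimal solution in $\T[\ii]^d$. \qed
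\end{cor}

\section{Stability and boundedness}
\label{sec-stability}

In Theorems \ref{teo-odd} and \ref{teo-stable}, $V$ is a germ of real analytic vector field at $(\R^n,0)$ with an isolated zero at the origin. The proofs apply without change to smooth vector fields satisfying a \L ojasiewicz inequality.

\begin{teoRM}
\label{teo-odd}
If $n$ is odd, then $V$ has a positive or a negative characteristic trajectory. It has both unless $\ind_0(V)=\pm1$.
\end{teoRM}

\begin{proof}
By \eqref{eq-sign}, $\ind_0(-V)=-\ind_0(V)$. So the two indices cannot both be $1$, and neither is $1$ unless $\ind_0(V)=\pm1$. Apply Theorem \ref{teo-analytic} to $V$ and $-V$.
\end{proof}

A product of plane rotations shows that this fails in every even dimension.

We say that $V$ has an \emph{invariant measure} if its local flow preserves a Borel measure that is finite on compact sets and positive on non-empty open sets. This is the case, for instance, if $V$ has zero divergence.

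\begin{teoRM}
\label{teo-stable}
If the origin is Lyapunov stable for $V$, then $\ind_0(V)=(-1)^n$. If moreover $V$ has an invariant measure, then $n$ is even. In particular, every isolated equilibrium of an analytic system with an invariant measure, in odd dimension, is unstable.
\end{teoRM}

\begin{proof}
A stable equilibrium has no negative characteristic trajectory. Hence $\ind_0(-V)=1$ by Theorem \ref{teo-analytic}, and \eqref{eq-sign} gives the first assertion.

Suppose now that $V$ has an invariant measure and that $n$ is odd. Then $\ind_0(V)=-1$, so there is a positive characteristic trajectory $x:[t_0,\infty)\to\R^n\setminus\{0\}$. Let $\varphi_t$ be the flow of $V$, and let $\mathcal B$ be a small closed ball centered at $0$ that does not contain $x(t_0)$. By stability, there is an open ball $\mathcal B'$ centered at $0$ such that the open set
\[
\Omega=\bigcup_{t\geq0}\varphi_t(\mathcal B')
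\]
is contained in $\mathcal B$. For $t\geq0$, the compact set $\varphi_t(\overline\Omega)$ is contained in $\overline\Omega$ and has the same measure. So the open set $\Omega\setminus\varphi_t(\overline\Omega)$ has measure zero, and is therefore empty. It follows that $\varphi_t(\overline\Omega)=\overline\Omega$ for all $t\geq0$. In other words, $\overline\Omega$ is also invariant in negative time. But $x(t)\in\mathcal B'$ for large $t$, so $x(t_0)\in\overline\Omega\subset\mathcal B$. This is a contradiction.
\end{proof}

Kelvin's classical theorem says that a non-degenerate equilibrium of a mechanical system with an odd degree of instability cannot be stabilized by gyroscopic or dissipative forces. Theorem \ref{teo-analytic} extends it to degenerate equilibria.

\begin{cor}
Consider an analytic system $y''=G(y,y')$, with $y\in\R^d$. Suppose that $F(y)=G(y,0)$ has an isolated zero at the origin, with $\ind_0(-F)\neq1$. Then the equilibrium is unstable, and there are non-constant motions tending to it in the past and in the future.
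\end{cor}

\begin{proof}
For $s\in[0,1]$, the vector field $(y,p)\mapsto(p,G(y,sp))$ vanishes only where $p=0$ and $F(y)=0$. So the index of the system is that of $(y,p)\mapsto(p,F(y))$, namely $(-1)^d\ind_0(F)=\ind_0(-F)$. The phase space has even dimension, so Theorem \ref{teo-analytic} applies in both directions of time.
\end{proof}

For a potential $U$, with any kinetic energy and any analytic forces that vanish at zero velocity, the hypothesis reads $\ind_0(\nabla U)\neq1$.

We finish with a global statement. If a vector field $V$ on $\R^n$ has compact zero set, its \emph{total index} is the degree of $V/|V|$ on a large sphere. When the zeros are isolated, it is the sum of their indices.

\begin{teoRM}
\label{teo-bounded}
Let $V$ be a polynomial vector field on $\R^n$ all of whose positive trajectories are bounded. Then $V$ has a zero. If its zero set is compact, its total index is $(-1)^n$.
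\end{teoRM}

\begin{proof}
We may assume that the zero set is compact, possibly empty. Let $\delta$ be the total index and $d$ the degree of $V$. Push $V$ forward by the inversion $y=x/|x|^2$ and multiply by $|y|^{2d}$. We obtain
\[
\widetilde V(y)=|y|^{2d}\Bigl(|y|^2\,V\bigl(y/|y|^2\bigr)-2\bigl\langle y,V\bigl(y/|y|^2\bigr)\bigr\rangle\,y\Bigr),
\]
which is a polynomial vector field with an isolated zero at $y=0$. The Poincar\'e--Hopf theorem on the sphere $S^n$ gives
\[
\ind_0(\widetilde V)+\delta=1+(-1)^n .
\]
If $\delta\neq(-1)^n$, then $\ind_0(\widetilde V)\neq1$, and Theorem \ref{teo-polynomial} gives a trajectory of $\widetilde V$ tending to $y=0$ in positive time. Its image under the inversion is, up to an increasing change of time, an unbounded positive trajectory of $V$. This contradicts the hypothesis. Hence $\delta=(-1)^n\neq0$, and in particular $V$ has a zero.
\end{proof}

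\end{document}
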